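# Contact-type hypersurfaces in $\mathbb R^4$ and $\mathbb{CP}^2$ are Stein fillable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the convex side of any contact-type hypersurface in $\mathbb R^4$ or $\mathbb{CP}^2$ is a Weinstein domain, after a symplectic deformation fixed near the boundary. For a Liouville subdomain no deformation is needed. This proves a conjecture of Breen, Roy and Wang and answers a question of Mark and Tosun. Like Cioba and Wendl, we start with seed curves outside the domain and push them through it. They sweep away the only obstruction to a strictly plurisubharmonic function.

## 1. Introduction

A *convex domain* in a symplectic 4-manifold $(X,\omega)$ is a compact connected codimension-zero submanifold $W$ with nonempty boundary, together with a primitive $\lambda$ of $\omega$ near $\partial W$ whose Liouville field points outward. It is *minimal* if its interior contains no embedded symplectic sphere of square $-1$. A primitive defined on all of $W$ is *Weinstein* if its Liouville field is gradient-like for a Morse function having $\partial W$ as its regular maximal level.

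We address two problems.

* **Conjecture** (Breen–Roy–Wang [BRW, Conjecture 1.7]). Every contact-type hypersurface in $(\mathbb R^4,\omega_{\rm st})$ is Stein fillable.
* **Question** (Mark–Tosun [MT2, Question 1.9]). Is the convex side of a contact-type hypersurface in $\mathbb{CP}^2$ necessarily a Weinstein domain?

### Previous results

In general, neither strong fillability [Gh] nor exact fillability [Bo] implies Stein fillability. Wendl [We] proved that minimal strong fillings of planar contact manifolds deform to Stein fillings. This has been extended to classes of planar spinal open books; see [LVW, BRW]. These results require a suitable open book on the boundary.

Breen, Roy and Wang [BRW] proved that Lagrangian disks in Weinstein 4-manifolds are regular up to deformation equivalence. This gives their conjecture for the hypersurfaces obtained by removing a Lagrangian disk from $B^4$.

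Mark and Tosun [MT1] found Floer-theoretic restrictions on contact-type hypersurfaces in $\mathbb R^4$. In [MT2] they constructed symplectic hypersurfaces disjoint from a domain that is assumed to be Weinstein. The extension of that construction to Liouville domains is raised as an open problem in [Be].

### New results

**Theorem A.** *Let $W$ be a minimal convex domain in a closed connected symplectic 4-manifold $(X,\omega)$. Assume one of the following.*

* *(a) $X\setminus W$ contains an embedded symplectic sphere of nonnegative square.*
* *(b) $b^+(X)=1$, $c_1(X)\cdot[\omega]>0$ and $c_1(X)^2\ge2$.*

*Then:*

1. *$W$ has a Weinstein form $\lambda_1$, equal to $\lambda$ near $\partial W$, such that $(1-t)\omega+t\,d\lambda_1$ is symplectic for all $t\in[0,1]$. In particular, $W$ has a Stein structure filling its contact boundary.*
2. *If $\lambda$ is a primitive of $\omega$ on all of $W$, then $\lambda+df$ is Weinstein for some function $f$ supported in the interior of $W$.*

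Condition (b) holds for $\mathbb{CP}^2$, and for every del Pezzo surface of degree at least 2 with any Kähler form.

**Corollary B.** *Every closed connected contact-type hypersurface in $\mathbb R^4$ or $\mathbb{CP}^2$ is Stein fillable. Its convex side satisfies both conclusions of Theorem A. In particular, every Liouville domain that embeds symplectically in $\mathbb R^4$ or $\mathbb{CP}^2$ is Weinstein, with the same symplectic form and the same boundary contact form.*

The next corollary extends Wendl's theorem. It covers all contact manifolds with a Liouville cobordism to the standard $S^3$, the class studied in [CW].

**Corollary C.** *Suppose a closed connected contact 3-manifold is the concave end of a strong symplectic cobordism whose convex end is planar. Then each of its minimal strong fillings is deformation equivalent to a Stein filling.*

### The method

Cioba and Wendl [CW] begin with seed curves near the convex end of a cobordism. They show that the evaluation map is open and that "nice curves degenerate nicely": the absence of intersections persists in limits. The curves must therefore travel all the way along a chosen path.

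Our argument has a similar outline, and we adopt their terms. If $W$ has no strictly plurisubharmonic function, it contains a compact set $K$ satisfying a maximum principle (§2). For us, the nice curves are those that miss $K$. We show that limits of nice curves are nice (§3), that nice curves can be pushed further (§4), and that seed curves exist (§5). So nice curves reach $K$, which is absurd.

Since $K$ need not be a curve, we use a comparison principle where [CW] uses intersection theory. Ideas are borrowed as follows.

* Section 2 adapts the duality arguments of Sullivan [Su] and Sibony [Si], and the local maximum sets of Słodkowski [Sl].
* Proposition 4.1 is a version of Shevchishin's saddle point property [Sh]. We give a direct proof.
* In §5 we add a large section to push a divisor off a set, as in Duval–Sibony [DS] and Auroux–Gayet–Mohsen [AGM].

### Conventions

For an almost complex structure $J$, put $d^c\varphi=-d\varphi\circ J$ and $L_\varphi(v)=dd^c\varphi(v,Jv)$. A smooth function is *psh* if $L_\varphi\ge0$, and *strictly psh* if $L_\varphi(v)>0$ for all $v\ne0$. We have

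$$L_{\chi\circ\varphi}(v)=\chi'L_\varphi(v)+\chi''\big(d\varphi(v)^2+d\varphi(Jv)^2\big).\tag{1}$$

In local coordinates,

$$L_\varphi(v)=D^2\varphi(v,v)+D^2\varphi(J_xv,J_xv)+d\varphi(B_x(v)),\tag{2}$$

where $B_x(v)$ is quadratic in $v$, smooth in $x$, and depends only on $J$. If $u$ is $J$-holomorphic in $\zeta=\zeta_1+i\zeta_2$ and $\partial_1=\partial/\partial\zeta_1$, then $\Delta(\varphi\circ u)=L_\varphi(\partial_1u)$.

A *curve* is a nonconstant $J$-holomorphic map from a closed connected Riemann surface, or its image. We use the standard theory of such curves [MS]. In §§2–4, $(X,J)$ is a closed almost complex 4-manifold.

## 2. The obstruction

A nonempty compact set $K\subset X$ is a *local maximum set* if no function that is strictly psh near a point $p\in K$ has a local maximum on $K$ at $p$. Every curve is a local maximum set, by the maximum principle. A local maximum set has no isolated points, since strictly psh functions exist locally.

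**Lemma 2.1.** *Let $Q\subset X$ be compact. Either some function is strictly psh near $Q$, or $Q$ contains a local maximum set.*

*Proof.* Let $P$ be the unit tangent bundle of $X$ restricted to $Q$. If the first alternative fails, the subspace $\{L_\varphi:\varphi\in C^\infty(X)\}$ of $C(P)$ misses the open cone of positive functions. By Hahn–Banach, there is a probability measure $\mu$ on $P$ with $\int L_\varphi\,d\mu=0$ for all $\varphi$. Let $K\subset Q$ be the projection of its support.

Suppose $\varphi$ is strictly psh near $p\in K$ and has a local maximum on $K$ there. Subtract a constant and a small multiple of $|x-p|^2$. We may then assume that $\varphi$ is strictly psh on a closed ball $B$ about $p$, that $\varphi(p)=0$, and that $\varphi<-\epsilon$ on $K\cap\partial B$ for some $\epsilon>0$.

Take a smooth convex function $\chi$ that vanishes on $(-\infty,-\epsilon]$ and has $\chi'>0$ elsewhere. Take a cutoff $\theta$ supported in $\operatorname{int}B$ and equal to 1 near $K\cap B\cap\{\varphi\ge-\epsilon\}$. Near each point of $K$, the function $\theta\,\chi(\varphi)$ equals either $0$ or $\chi(\varphi)$. By (1), its Levi form is nonnegative over $K$ and positive over $p$. Its $\mu$-integral is therefore positive, a contradiction. ∎

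**Lemma 2.2.** *A local maximum set $K$ contained in a finite union $C$ of curves contains one of those curves.*

*Proof.* Outside a finite set, $C$ is a disjoint union of connected embedded Riemann surfaces, one for each distinct curve. Since $K$ has no isolated points, it meets one of them, say $C^\circ$.

Suppose $C^\circ\not\subset K$. In a suitable holomorphic chart on $C^\circ$, the disk $\{|\zeta|<1\}$ misses $K$ and its boundary contains a point $p\in K$. Near $p$, the function $|\zeta|^{-2}$ is strictly subharmonic, and it has a maximum on $K$ at $p$.

Extend it smoothly to a neighborhood of $p$ in $X$ and add $A\operatorname{dist}(\cdot,C^\circ)^2$. At $p$, the Levi form of the squared distance is nonnegative with kernel $T_pC^\circ$. So the sum is strictly psh near $p$ for large $A$, a contradiction. ∎

## 3. Disjointness persists in limits

Fix a $J$-invariant Riemannian metric on $X$. For a nonzero covector $p$, let $\xi_p=\ker p\cap\ker(p\circ J)$. This is a complex line.

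**Lemma 3.1.** *Let $O_1,O_2$ be local maximum sets. Let $\Phi$ be smooth near $(x,y)\in O_1\times O_2$, with a local minimum on $O_1\times O_2$ there. Suppose $p_1=d_x\Phi$ and $p_2=d_y\Phi$ are nonzero. Then, for the product almost complex structure,*

$$L_\Phi(v_1,v_2)\ge0\qquad\text{for all }v_1\in\xi_{p_1},\ v_2\in\xi_{p_2}.$$

*Proof.* Work in coordinates. Call $(p,S)$ a *superjet* of a set $O$ at $x\in O$ if

$$p(x'-x)+\tfrac12S(x'-x,x'-x)\ge-o(|x'-x|^2)\qquad(x'\in O).$$

We claim that if $O$ is a local maximum set and $p\neq0$, then

$$S(v,v)+S(Jv,Jv)+p(B_x(v))\ge0\qquad(v\in\xi_p).\tag{3}$$

Otherwise, add a small positive multiple of $|x'-x|^2$ to the quadratic polynomial above. This gives a function $q$ with a local minimum on $O$ at $x$ and with $L_q$ negative on $\xi_p$. By (1), $e^{-Aq}$ is strictly psh near $x$ for large $A$, a contradiction. By continuity, (3) also holds for limits of superjets, provided the limiting covector is nonzero.

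Now apply the theorem on sums [CIL, Theorem 3.2] to the zero functions on the locally compact sets $O_1,O_2$. It says that for each $\epsilon>0$ there are limits of superjets $(p_1,S_1)$ of $O_1$ at $x$ and $(p_2,S_2)$ of $O_2$ at $y$ with

$$S_1\oplus S_2\le D^2\Phi+\epsilon(D^2\Phi)^2.$$

Evaluate this on $(v_1,v_2)$ and on $(Jv_1,Jv_2)$, and add. Then use (2) and (3), and let $\epsilon\to0$. ∎

The important feature of the next estimate is that its right side grows only linearly in $dh$.

**Lemma 3.2.** *There is a constant $C_0$, and for each $M$ a number $\ell_M>0$, with the following property. Let $O_1,O_2$ be local maximum sets, and let $h$ be smooth near $x$. Suppose that*

$$\Phi(x',y')=\log\operatorname{dist}(x',y')-h(x')$$

*has a local minimum on $O_1\times O_2$ at $(x,y)$, where $0<\operatorname{dist}(x,y)<\ell_M$ and $|dh_x|\le M$. Then some unit vector $v\in T_xX$ satisfies*

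$$L_h(v)\le C_0\big(1+|dh(v)|+|dh(Jv)|\big).$$

*Proof.* Use one of finitely many fixed charts containing both points. Put $w=y-x$ and $\ell=|w|$. All implied constants below are independent of $h$ and $M$.

Regard $\Lambda=\log\operatorname{dist}$ as a function of $(x,w)$. The squared distance is smooth and equals $Q_x(w)+O(|w|^3)$, where $Q_x$ is the metric at $x$. So $\Lambda=\Lambda_0+\Lambda_1$, where $\Lambda_0=\frac12\log Q_x(w)$ and

$$\partial_x^i\partial_w^j\Lambda_0=O(\ell^{-j}),\qquad \partial_x^i\partial_w^j\Lambda_1=O(\ell^{1-j})\qquad(1\le i+j\le2).\tag{4}$$

The covectors of Lemma 3.1 are

$$p_1=\partial_x\Lambda-\partial_w\Lambda-dh,\qquad p_2=\partial_w\Lambda.$$

Both are nonzero if $\ell_M$ is small, because $|\partial_w\Lambda|$ is comparable to $1/\ell$. Choose a unit vector $v\in\xi_{p_1}$ and put $\tau=1+|dh(v)|+|dh(Jv)|$. Shrink $\ell_M$ so that $\ell\tau\le1$.

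*Choice of the second vector.* From $v\in\xi_{p_1}$ and $J_y-J_x=O(\ell)$ we get $p_2(v)=O(\tau)$ and $p_2(J_yv)=O(\tau)$. The map $a\mapsto(p_2(a),p_2(J_ya))$ sends $w$ to $(1,0)+O(\ell)$ and $J_xw$ to $(0,-1)+O(\ell)$. Hence there is

$$a\in\operatorname{span}(w,J_xw)\quad\text{with}\quad |a|=O(\ell\tau),\quad v+a\in\xi_{p_2}.$$

In the coordinates $(x,w)$, the vector $V=(v,v+a)$ becomes $(v,a)$. Its image under the product almost complex structure becomes $(J_xv,a')$, where $a'=J_xa+O(\ell)$.

*Estimate of $L_\Lambda(V)$.* We use (2). By (4), the terms involving $\partial_x^2\Lambda$ or $\partial_x\partial_w\Lambda$ are $O(\tau)$.

The function $\Lambda_0(x,\cdot)$ is harmonic on the punctured $J_x$-complex line through $w$. So

$$\partial_w^2\Lambda_0(a,a)+\partial_w^2\Lambda_0(J_xa,J_xa)=0,$$

and therefore

$$\partial_w^2\Lambda(a,a)+\partial_w^2\Lambda(a',a')=O\Big(\frac{|a|^2}{\ell}+\frac{|a|\ell+\ell^2}{\ell^2}\Big)=O(\tau).$$

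The first-order term is

$$\partial_x\Lambda(B_x(v))+\partial_w\Lambda\big(B_y(v+a)-B_x(v)\big)=O(\tau).$$

Thus $L_\Lambda(V)\le C_0\tau$. Lemma 3.1 gives $0\le L_\Lambda(V)-L_h(v)$, as required. ∎

**Proposition 3.3.** *Let $K$ be a local maximum set that contains no curve. Let $C_n$ be curves disjoint from $K$ that converge, in the Hausdorff sense, to a finite union $C$ of curves. Then $C\cap K=\varnothing$.*

*Proof.* Suppose not. By Lemmas 2.1 and 2.2, some function $g$ is strictly psh near the closure of an open neighborhood $U$ of $C\cap K$. Normalize $g$ so that, on $\overline U$, we have $g\ge0$ and $L_g\ge1$ on unit vectors.

Put $h=e^{Ag}$ with $A>\max(2C_0,2C_0^2)$. For a unit vector $v$, let $t=(dg(v)^2+dg(Jv)^2)^{1/2}$. Since $\frac12+At^2\ge2C_0t$, formula (1) gives

$$L_h(v)\ge Ae^{Ag}(1+At^2)>C_0+2C_0Ae^{Ag}t\ge C_0\big(1+|dh(v)|+|dh(Jv)|\big).\tag{5}$$

Minimize $\log\operatorname{dist}(x,y)-h(x)$ over $(C_n\cap\overline U)\times K$. The minimum is finite, and it tends to $-\infty$ because $C\cap K\ne\varnothing$. So the minimizers $(x_n,y_n)$ satisfy $\operatorname{dist}(x_n,y_n)\to0$.

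The compact set $C\cap\partial U$ misses $K$, so $x_n\in U$ for large $n$. Lemma 3.2 now contradicts (5). ∎

## 4. Curves can be pushed further

Let $u:(\Sigma,j)\to X$ be a simple curve of genus $g$. Put $E=u^*TX$ and $c_1(u)=\deg E$. The linearized Cauchy–Riemann operator is

$$\mathbf L(\nu,y)=D\nu+\tfrac12J\circ du\circ y.$$

Here $\nu$ is a section of $E$, $y$ is a variation of $j$, and $D$ is a real-linear Cauchy–Riemann operator. Let $\mathcal T$ be the space of smooth solutions of $\mathbf L(\nu,y)=0$.

Call $J$ *generic* if every simple curve has the following two properties.

* **(G1)** $\mathbf L$ is surjective, with $y$ ranging over a suitable finite-dimensional space.
* **(G2)** If $du(x)=0$, then the vectors $\partial_1\nu(x)$ for $(\nu,y)\in\mathcal T$, together with the second derivatives of $u$ at $x$, span $T_{u(x)}X$.

Property (G1) implies the index inequality $c_1(u)+g-1\ge0$. It also implies that any finite subset of $\mathcal T$ is tangent to a smooth family of curves through $u$. Property (G2) says that $(u,j,x)\mapsto du(x)$ is transverse to zero on the moduli space with one marked point. The derivatives in (G2) are well defined because $du(x)=0$.

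Generic structures are $C^\infty$-dense among those compatible with a symplectic form. For (G1) this is standard, and (G2) is the 1-jet transversality theorem of Oh and Zhu [OZ].

**Proposition 4.1.** *Let $J$ be generic, let $u$ be simple with $c_1(u)\ge2$, and let $z\in\Sigma$. Let $f$ be a smooth function near $u(z)$ with $df_{u(z)}\ne0$. Then there are curves $u'$ arbitrarily close to $u$, and points $z'$ arbitrarily close to $z$, with $f(u'(z'))>f(u(z))$.*

*Proof.* Suppose instead that $(u,z)$ is a local maximum of $f(u'(z'))$. We will use the fact that a null vector of a semidefinite form lies in its kernel.

First suppose $du(z)=0$. The Hessian of $f\circ u$ at $z$ is semidefinite and has trace $L_f(\partial_1u)=0$, so it vanishes. Thus $df$ annihilates the second derivatives of $u$ at $z$. In any family of curves, the mixed second derivatives $df(\partial_1\nu(z))$ must then vanish too. This contradicts (G2).

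From now on, $du(z)\ne0$.

**Step 1: a Lagrange multiplier.** The functional $df(\nu(z))$ vanishes on $\mathcal T$. Apply (G1) with $\nu\in W^{1,p}$, $p>2$. We obtain a nonzero $E^*$-valued $(1,0)$-form $\psi$ of class $L^{p/(p-1)}$ such that

$$df(\nu(z))=\operatorname{Re}\int_\Sigma\psi\wedge\mathbf L(\nu,y).\tag{6}$$

This holds for all smooth $y$. Indeed, by surjectivity, any smooth pair differs by an element of $\mathcal T$ from one whose $y$ lies in the chosen finite-dimensional space.

Taking $\nu=0$ shows that $\psi$ annihilates the image of $du$. Taking $y=0$ shows that $\psi$ satisfies a linear Cauchy–Riemann equation away from $z$. By the similarity principle, $\psi$ is locally a continuous invertible matrix times a function that is holomorphic away from $z$. Since $\psi$ is integrable, it has at worst a simple pole at $z$. So it has a finite order $m_x$ at each point $x$, with $m_z\ge-1$ and $m_x\ge0$ for $x\neq z$.

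**Step 2: a degree count.** The similarity principle also gives $\partial_1u=\zeta^{k_x}\sigma(\zeta)$ near each point $x$, with $\sigma$ continuous and nonzero. So the image of $du$ extends to a continuous complex line bundle $T\subset E$ of degree $\chi(\Sigma)+\sum k_x$.

The form $\psi$ is a section of $T^*\Sigma\otimes(E/T)^*$, which has degree $\sum k_x-c_1(u)$. Hence

$$\sum_x(k_x-m_x)=c_1(u)\ge2.$$

The point $z$ contributes at most 1. So there is a point $x\ne z$ with $0\le m:=m_x<k_x$. In a coordinate $\zeta$ centered at $x$,

$$\psi=\zeta^m(\psi_0+o(1))\,d\zeta,\qquad\psi_0\ne0.$$

The covector $\psi_0$ annihilates $T_x$, and $T_x$ contains the second derivatives of $u$ at $x$. To contradict (G2), it is enough to prove

$$\psi_0(\partial_1\nu(x))=0\qquad\text{for all }(\nu,y)\in\mathcal T.\tag{7}$$

**Step 3: special tangent vectors.** Let $\beta$ be a cutoff that equals 1 near $x$ and is supported in a small disk missing $z$. For $a\in\mathbb C$, regard $w_a=\beta a\zeta^{-m-1}$ as a real vector field on $\Sigma\setminus\{x\}$. Put

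$$v_a=du(w_a),\qquad y_a=\mathcal L_{w_a}j.$$

By reparametrization invariance, $\mathbf L(v_a,y_a)=0$ away from $x$. Near $x$ we have $y_a=0$, and $v_a$ is bounded because $k_x\ge m+1$. So $v_a$ is a weak solution across $x$, and hence is smooth. Thus $(v_a,y_a)\in\mathcal T$.

Since $v_{ia}=Jv_a$ and $du(x)=0$, we have

$$\partial_1v_a(x)=a\,\partial_1v_1(x).\tag{8}$$

**Step 4: the Hessian.** Fix $(\nu,y)\in\mathcal T$. Take a smooth family of curves whose tangent space contains $(\nu,y)$ and all the $(v_a,y_a)$. Let $H$ be the Hessian at $u$ of the function $u'\mapsto f(u'(z))$ on this family. We claim that

$$H(v_a,\nu)=\operatorname{Re}\big(2\pi i\,a\,\psi_0(\partial_1\nu(x))\big).\tag{9}$$

Take a two-parameter subfamily $(u_{s,t},j_{s,t})$ whose derivatives at the origin are $(v_a,y_a)$ and $(\nu,y)$. On compact subsets of $\Sigma\setminus\{x\}$, reparametrize it by the time-$s$ flow of $-w_a$. The new family has zero $s$-derivative at the origin. Its mixed derivative $(\eta,y')$ therefore satisfies $\mathbf L(\eta,y')=0$ on $\Sigma\setminus\{x\}$. Since $w_a=0$ near $z$, we have $H(v_a,\nu)=df(\eta(z))$.

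Because $du(x)=0$, the linearized equation shows that $d\nu(x)$ is complex linear. So, in coordinates near $x$,

$$\eta=\partial_s\partial_tu_{s,t}\big|_{0}-d\nu(w_a)=-a\zeta^{-m-1}\partial_1\nu(x)+O(|\zeta|^{-m}).$$

Hence

$$\psi(\eta)=\big(-a\,\psi_0(\partial_1\nu(x))+o(1)\big)\frac{d\zeta}{\zeta}.$$

Let $\gamma_\epsilon$ be a monotone radial cutoff that vanishes near $x$ and equals 1 outside $\{|\zeta|<\epsilon\}$. Applying (6) to $(\gamma_\epsilon\eta,\gamma_\epsilon y')$ gives

$$df(\eta(z))=\operatorname{Re}\int\psi(\eta)\wedge d\gamma_\epsilon.$$

Since $\int\zeta^{-1}d\zeta\wedge d\gamma_\epsilon=-2\pi i$, letting $\epsilon\to0$ proves (9).

By (8) and (9), $H(v_a,v_a)=\operatorname{Re}(ca^2)$ for some $c\in\mathbb C$. As $H$ is semidefinite, $c=0$. So every $v_a$ lies in the kernel of $H$. Now (9) gives (7), contradicting (G2). ∎

## 5. Seed curves

Let $W$ be a convex domain and put $Y=\partial W$. The Liouville flow gives a collar $V=[-\delta,\delta]\times Y$ on which $\lambda=e^r\alpha$, with $W\cap V=\{r\le0\}$. Put $\xi=\ker dr\cap\ker\alpha$.

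A compatible $J$ is *cylindrical* on $V$ if it is $r$-invariant, preserves $\xi$, and sends $\partial_r$ to the Reeb field of $\alpha$. In that case $d^c(e^r)=\lambda$.

**Proposition 5.1.** *Let $W$ be a convex domain in any closed symplectic 4-manifold $X$. Then $X\setminus W$ contains a closed connected embedded symplectic surface of positive square.*

We use the following known result. Property (T1) is Donaldson's theorem [Do]. Mohsen's theorem [Mo, §2.2] achieves (T2) by an arbitrarily small further perturbation, which preserves (T1).

**Theorem (Donaldson, Mohsen).** *Let $X$ be a closed manifold with a symplectic form $\Omega$ and a compatible $J$. Let $\mathcal E$ be a Hermitian line bundle with a unitary connection of curvature $-i\Omega$. Let $Y'\subset X$ be a closed real hypersurface. Then there are constants $C,\eta>0$ and, for all large $k$, sections $s_k$ of $\mathcal E^k$ such that*

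$$|s_k|\le C,\qquad|\bar\partial s_k|\le C,\qquad|\nabla s_k|\le C\sqrt k,\qquad|\nabla^2s_k|\le Ck,$$

*and*

* *(T1) at points of $X$ where $|s_k|\le\eta$, we have $|\nabla s_k|\ge\eta\sqrt k$;*
* *(T2) at points of $Y'$ where $|s_k|\le\eta$, the restriction of $\nabla s_k$ to $TY'\cap JTY'$ has norm at least $\eta\sqrt k$.*

*Proof of Proposition 5.1.* **The line bundle.** Extend $\lambda$ from a neighborhood of $V$ to a 1-form $\tilde\lambda$ on $X$. The closed form $\omega-d\tilde\lambda$ has compact support in $X\setminus V$. Add to $\omega$ a small closed form supported in $X\setminus V$, obtaining a symplectic form $\omega'$ for which $[\omega'-d\tilde\lambda]\in H^2(X,V;\mathbb R)$ is rational.

For a suitable $M>0$, there is then a line bundle with curvature $-iM(\omega'-d\tilde\lambda)$ that is trivial over $V$, together with its connection. Add $-iM\tilde\lambda$ to the connection. We obtain a bundle $\mathcal E$ of curvature $-iM\omega'$, with connection $d-iM\lambda$ over $V$.

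Choose an $\omega'$-compatible $J$ that is cylindrical on $V$. If $\omega'$ is close enough to $\omega$, we can also arrange that $\omega$ tames $J$. Apply the theorem with $Y'=\{r=\delta/2\}$.

**The modified section.** Put $\varrho=M(e^r-e^{\delta/2})$. Over $V$, consider the section $\tau_k=e^{-k\varrho}$ of $\mathcal E^k$. We have

$$\nabla\tau_k=-k(d\varrho+i\,d^c\varrho)\,\tau_k.$$

So $\bar\partial\tau_k=0$, and $\nabla\tau_k$ vanishes on $\xi$.

Let $N=X\setminus\operatorname{int}W$. Take a cutoff $\theta(r)$ equal to 1 for $r\le3\delta/4$ and to 0 near $r=\delta$. On $N$, define

$$t_k=s_k+\theta\tau_k.$$

For large $k$, the term $\tau_k$ dominates along $\partial N$, so $t_k$ has no zeros there. Also, $|\bar\partial t_k|$ is bounded independently of $k$.

We claim that $|\nabla t_k|\ge\frac12\eta\sqrt k$ at every zero of $t_k$, for large $k$. There are three cases.

*Case 1: the zero lies outside $V$, or $\varrho\ge k^{-3/4}$ there.* Then $\theta\tau_k$ and its derivative are $O(ke^{-k^{1/4}})$, and (T1) gives the claim.

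In the other cases $\varrho<k^{-3/4}$, so $\theta=1$ and $|\tau_k|=|s_k|\le C$. This forces $|\varrho|\le k^{-3/4}$ for large $k$.

*Case 2: $|s_k|\ge\eta/2$.* Then $|\nabla\tau_k|$ is at least a positive constant times $k$, while $|\nabla s_k|\le C\sqrt k$.

*Case 3: $|s_k|<\eta/2$.* Some point of $Y'$ lies within distance $O(k^{-3/4})$. At that point $|s_k|\le\eta/2+O(k^{-1/4})\le\eta$, so (T2) applies there. By the bound on $\nabla^2s_k$, the restriction of $\nabla s_k$ to $\xi$ at our zero has norm at least $\eta\sqrt k-O(k^{1/4})$. Since $\nabla\tau_k|_\xi=0$, the claim follows.

Thus $Z=t_k^{-1}(0)$ is a closed embedded surface in $\operatorname{int}N$, with tangent planes $O(k^{-1/2})$-close to complex lines. For large $k$ it is $\omega$-symplectic.

**Its square.** Let $\beta(r)$ increase from 0 near $r=0$ to 1 near $r=\delta$. Let $\sigma$ be the 2-form on $N$ equal to $d(\beta\lambda)$ on $V\cap N$ and to $\omega'$ elsewhere. The class of $Z$ is Poincaré dual to the first Chern class of $\mathcal E^k|_N$ relative to the trivialization on $\partial N$. This class is $\frac{kM}{2\pi}[\sigma]$.

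The form $\sigma\wedge\sigma$ is nonnegative and somewhere positive. Hence $Z\cdot Z>0$, and some component of $Z$ has positive square. ∎

## 6. Proof of the main results

Assume the hypotheses of Theorem A. In case (a), $X$ is rational or ruled by McDuff's theorem [Mc]. So $b^+(X)=1$ in both cases.

We use the light cone lemma: if classes $A,B$ have nonnegative square and positive area, then $A\cdot B\ge\sqrt{A^2B^2}$, with equality only if they are proportional. We also use the adjunction formula. For a simple curve of genus $g$ in class $B$, it reads

$$B^2=c_1(B)+2g-2+2d,\tag{10}$$

where the integer $d\ge0$ vanishes exactly when the curve is embedded.

In case (b),

$$\text{every simple curve with }B^2\ge0\text{ has }c_1(B)\ge2.\tag{11}$$

Indeed, the light cone lemma gives $c_1(B)>0$ and $c_1(B)^2\ge2B^2$. If $c_1(B)=1$, then $B^2$ is odd by (10), which is impossible.

### Choice of $J$

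Take as seed the given sphere in case (a), and the surface from Proposition 5.1 in case (b). Shrink the collar $V$ so that it misses the seed. Choose a compatible $J_0$ that is cylindrical on $V$ and makes the seed holomorphic.

The seed has $c_1\ge2$, by (10) or (11). Embedded curves with $c_1\ge1$ are automatically regular [HLS], so the seed persists under small changes of $J_0$. Choose a generic compatible $J$ so close to $J_0$ that the seed persists in $X\setminus W$ and $\rho=e^r$ is strictly $J$-psh on $V$.

By (10) and the index inequality, a simple $J$-curve of negative square is an embedded sphere of square $-1$, with $c_1=1$.

Let $\mathcal C$ be the set of simple $J$-spheres in case (a), and the set of all simple $J$-curves in case (b). In both cases, any member of $\mathcal C$ with $c_1\le1$ is a sphere with $c_1=1$.

There are only finitely many such spheres below any area bound. Indeed, they are isolated by (G1). They cannot degenerate to nodal or multiply covered spheres, because every simple sphere has $c_1\ge1$. So Gromov compactness gives finiteness.

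### The sweeping argument

**Lemma 6.1.** *Let $U\subsetneq X$ be open. Suppose every Gromov limit of curves in $U$ lies in $U$. Then $U$ contains no member of $\mathcal C$ with $c_1\ge2$.*

*Proof.* Suppose it contains one, of genus $g$ and area $A$. Let $S$ be the union of all curves in $U$ of genus at most $g$ and area at most $A$. By Gromov compactness and the hypothesis, $S$ is compact. Let $R$ be the finite union of the members of $\mathcal C$ with $c_1\le1$ and area at most $A$.

The set $X\setminus R$ is open, dense and connected. It meets both $S$ and $X\setminus S$. So it contains a boundary point $q$ of $S$.

Choose $y\notin S$ very close to $q$, and let $p$ be a point of $S$ nearest to $y$. Then $p\notin R$. The function $f=-\operatorname{dist}(\cdot,y)$ is smooth near $p$, has $df_p\ne0$, and attains its maximum over $S$ at $p$.

The point $p$ lies on a simple curve $u$ in $U$ of genus at most $g$ and area at most $A$. This curve belongs to $\mathcal C$, and $c_1(u)\ge2$ because $p\notin R$. All curves close to $u$ lie in $U$ and have the same genus and area, so they lie in $S$. This contradicts Proposition 4.1. ∎

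**Lemma 6.2.** *$W$ contains no $J$-curve.*

*Proof.* By the maximum principle for $\rho$, any curve in $W$ lies in $\operatorname{int}W$. So Lemma 6.1 applies to $U=\operatorname{int}W$.

Suppose $W$ contains a simple curve, in class $B$. By minimality, $B^2\ge0$. In case (b), this contradicts (11) and Lemma 6.1.

In case (a), $B$ is orthogonal to the class of the seed. By the light cone lemma, $B^2=0$ and $B$ is a positive multiple of that class. So $c_1(B)>0$, and (10) gives $g=0$ and $c_1(B)=2$. This again contradicts Lemma 6.1. ∎

**Proposition 6.3.** *Some function $h$ is strictly $J$-psh near $W$.*

*Proof.* Otherwise, Lemma 2.1 gives a local maximum set $K\subset W$. By Lemma 6.2, $K$ contains no curve. By Proposition 3.3, the open set $U=X\setminus K$ satisfies the hypothesis of Lemma 6.1. But $U$ contains the seed, a contradiction. ∎

### Proof of Theorem A

Let $W'=W\setminus\{r>-\delta/3\}$. Interpolate between $J$ and $J_0$ to get an almost complex structure $J'$ on $W$ that equals $J$ near $W'$ and $J_0$ near $\partial W$. If $J$ was chosen close enough to $J_0$, then $\omega$ tames $J'$, and $\rho$ is strictly $J'$-psh on $V\cap W$.

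Choose a smooth convex nondecreasing function $\chi$ that is constant for $t\le e^{-5\delta/6}$ and equals $t$ for $t\ge e^{-\delta/2}$. Extend $\chi(\rho)$ by a constant over the rest of $W$. Choose a cutoff $\theta$ equal to 1 near $W'$ and to 0 near $\partial W$. Put

$$\varphi=\chi(\rho)+\epsilon\theta h.$$

On $W'$, the first term is psh and the second is strictly psh. On $\{-\delta/2\le r\le0\}$, the first term is strictly psh. So for small $\epsilon>0$, the function $\varphi$ is strictly $J'$-psh on $W$. It equals $\rho$ near $\partial W$, which is its regular maximal level. A small perturbation in the interior makes it Morse.

Put $\lambda_1=-d\varphi\circ J'$. Then $\lambda_1=\lambda$ near $\partial W$. Both $\omega$ and $d\lambda_1$ tame $J'$, so all their convex combinations are symplectic. The Liouville field $Z_1$ of $\lambda_1$ satisfies

$$d\varphi(Z_1)=\lambda_1(J'Z_1)=d\lambda_1(Z_1,J'Z_1)\ge c\big(|Z_1|^2+|d\varphi|^2\big)$$

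for some $c>0$. Thus $\lambda_1$ is Weinstein. Every Weinstein domain is Weinstein homotopic to a Stein domain [CE, Theorem 13.5]. This proves part 1.

For part 2, put $\lambda_t=(1-t)\lambda+t\lambda_1$, and define vector fields $v_t$ by

$$\iota_{v_t}d\lambda_t=\lambda-\lambda_1.$$

They vanish near $\partial W$. Their flow $F_t$ satisfies

$$\tfrac{d}{dt}F_t^*\lambda_t=d\big(F_t^*(\lambda_t(v_t))\big).$$

So the Weinstein form $F_1^*\lambda_1$ equals $\lambda+df$, where $f$ vanishes near $\partial W$. ∎

### Proof of Corollary B

A closed connected hypersurface in $\mathbb{CP}^2$ separates it. If the hypersurface is of contact type, one side is a convex domain. That side is minimal, because the intersection form of $\mathbb{CP}^2$ is positive definite. So Theorem A(b) applies.

A compact subset of $\mathbb R^4$ lies in a ball, which embeds symplectically in a rescaled $\mathbb{CP}^2$ away from the line at infinity. This reduces the case of $\mathbb R^4$ to that of $\mathbb{CP}^2$. The convex side is the bounded one, since the surface given by Proposition 5.1 must meet the line at infinity. ∎

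### Proof of Corollary C

Glue the cobordism to the filling, after rescaling and inserting a piece of the symplectization. The result is a strong filling of a planar contact manifold. By [Et, proof of Theorem 4.1], such a filling embeds in a closed symplectic 4-manifold with a symplectic sphere of square zero in its complement. Apply Theorem A(a) to the original filling. ∎
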